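\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Li}{\mathbb L}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\del}{\partial}
\newcommand{\hf}{\widehat{HF}}
\newcommand{\chat}{\hat c}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}

\begin{document}
\title[Tight contact $(+1)$--surgeries]{Tight contact $(+1)$--surgeries with vanishing Ozsv\'ath--Szab\'o invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd integer $t$ we construct a Legendrian knot in the standard contact three--sphere, with Thurston--Bennequin invariant $t$, all of whose contact surgeries are tight, although its contact $(+1)$--surgery has vanishing Ozsv\'ath--Szab\'o invariant. In particular, the condition $\tb\leq -2$ does not force contact $(+1)$--surgery to be overtwisted.
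\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Every closed contact 3--manifold can be presented by contact $(\pm1)$--surgeries on a Legendrian link in $(S^3,\xi_{st})$ \cite{DG1}, and $(-1)$--surgeries preserve tightness \cite{Wa}. The first case in which it is hard to read tightness off such a presentation is therefore that of the manifold $(Y_K,\xi_K)$ obtained by contact $(+1)$--surgery along a single Legendrian knot $K\subset(S^3,\xi_{st})$.

Lisca and Stipsicz proved that $(Y_K,\xi_K)$ is overtwisted when a front of $K$ contains a certain configuration \cite[Theorem~1.1]{LS2}, and deduced that it is overtwisted for all negative torus knots. They also showed that the contact Ozsv\'ath--Szab\'o invariant $c^+(Y_K,\xi_K)$ vanishes whenever $\tb(K)\leq-2$ \cite[Proposition~1.4]{LS2}. These results raise two questions about how far the overtwistedness theorem extends.
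\begin{enumerate}
\item[(a)] Is $(Y_K,\xi_K)$ overtwisted whenever $\tb(K)\leq-2$?
\item[(b)] Is $(Y_K,\xi_K)$ overtwisted whenever $\chat(Y_K,\xi_K)\in\hf(-Y_K)$ vanishes?
\end{enumerate}
Conway posed (a), and answered it affirmatively when $|\rot(K)|\geq 2g(K)+\tb(K)$ \cite{Con1} and for the figure--eight knot \cite{Con2}. Further sufficient conditions for overtwistedness appear in \cite{On,DLW2}. Golla \cite{Go} and Mark and Tosun \cite{MT} determined exactly when $\chat(Y_K,\xi_K)$ vanishes, and Ding, Li and Wu \cite{DLW1} record tightness in that case as an open problem. We answer both questions in the negative.

\begin{thm}\label{t:main}
For every odd integer $t$ there is a Legendrian knot $K\subset(S^3,\xi_{st})$ with $\tb(K)=t$ and $\rot(K)=0$ such that
\begin{enumerate}
\item every contact surgery along $K$, with any nonzero rational coefficient, is tight;
\item $\chat(Y_K,\xi_K)=0$, and hence $c^+(Y_K,\xi_K)=0$.
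\end{enumerate}
\end{thm}

Conway conjectured, more generally, that contact $(+n)$--surgery along a null--homologous Legendrian knot with $\tb\leq-2$ is overtwisted for $0<n<|\tb|$. Onaran \cite{On} disproved this for knots in general tight 3--manifolds. In $S^3$, counterexamples with large $n$ can be obtained by applying \cite{Go} and \cite{Hom} to negative cables of the right--handed trefoil. Theorem~\ref{t:main} shows that the conjecture fails in $S^3$ for every $n$, including $n=1$.

\begin{rem}
For $t\neq-1$, the tight manifold $(Y_K,\xi_K)$ of Theorem~\ref{t:main} also has vanishing contact homology and admits no weak filling, by \cite{ALZ}.
\end{rem}

Theorem~\ref{t:main} follows from the next result, which says that the Thurston--Bennequin invariant can be shifted by any even number without losing a tight surgery.

\begin{thm}\label{t:shift}
Let $K_0\subset(S^3,\xi_{st})$ be a Legendrian knot and $d$ an even integer. There is a Legendrian knot $K\subset(S^3,\xi_{st})$ with
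\[
\tb(K)=\tb(K_0)+d,\qquad \rot(K)=\rot(K_0),\qquad \chat(Y_K,\xi_K)=0,
\]
such that a contact surgery along $K$ is tight whenever the corresponding contact surgery along $K_0$ is tight.
\end{thm}

Applying it to cables of the trefoil, we reach all values of the classical invariants.

\begin{thm}\label{t:rot}
Let $t$ and $\rho$ be integers with $t+\rho$ odd. There is a Legendrian knot $K\subset(S^3,\xi_{st})$ with $\tb(K)=t$ and $\rot(K)=\rho$ which has a tight contact $r$--surgery for every rational $r>0$ with $1/r\notin\Z$.
\end{thm}

\begin{rem}
By Theorems~\ref{t:main} and~\ref{t:rot}, the numbers $\tb$, $\rot$ and $r$ alone can force all contact $r$--surgeries to be overtwisted only if $\rot\neq0$ and $r=1/n$ for a positive integer $n$. We do not settle this remaining case.
\end{rem}

The proof of tightness starts from a graph manifold with an infinite cover modelled on a tree. Each compact part of this cover embeds in a Liouville connect sum \cite{Av} of copies of the standard $S^3$ and $S^1\times S^2$, so the graph manifold is tight. Wand's theorem then carries tightness over to surgeries on knots in $S^3$. For the vanishing of $\chat$ we compare with an overtwisted surgery by means of smooth cobordism maps, an idea taken from the proof of \cite[Proposition~1.4]{LS2}.

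Section~\ref{s:prelim} collects the results we need. In Section~\ref{s:links} we construct the graph manifold and two Legendrian links related to it. Theorems~\ref{t:main} and~\ref{t:shift} are proved in Section~\ref{s:proofs}, and Theorem~\ref{t:rot} in Section~\ref{s:examples}.

\section{Preliminaries}\label{s:prelim}

Contact structures are positive and cooriented, links are oriented, and Floer homology has coefficients in $\Z/2\Z$. For convex surfaces we refer to \cite{Ho,EH1}. The \emph{standard unknot} is the Legendrian unknot with $\tb=-1$.

\subsection*{Contact surgery}
A contact $r$--surgery replaces a standard neighborhood of a Legendrian knot by a tight solid torus, with $r$ measured from the contact framing. Surgeries on two knots \emph{correspond} if they use the same coefficient and the same tight solid torus. Contact $(+1)$-- and $(-1)$--surgeries along a knot and its Legendrian push--off cancel. For $k>0$, contact $\frac1k$--surgery is $(+1)$--surgery along $k$ push--offs, and every positive contact surgery is a $\frac1k$--surgery followed by Legendrian surgeries. Negative contact surgeries are sequences of Legendrian surgeries \cite{DG1,DGS}.

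\begin{thm}[Colin \cite{Co1}, Wand \cite{Wa}]\label{t:wand}
Connected sums and Legendrian surgeries of closed, tight contact 3--manifolds are tight. \qed
\end{thm}

Let $J$ be the Legendrian right--handed trefoil with $\tb(J)=1$ and $\rot(J)=0$. Its contact $\frac1k$--surgeries are tight \cite{LS1} (see also \cite[Theorem~1.2]{MT}). Hence all contact surgeries along $J$ are tight.

For a Legendrian link $\Li=L_1\cup\dots\cup L_k\subset(S^3,\xi_{st})$, let $Y_\Li$ be the contact manifold obtained by $(+1)$--surgery on all components. Let $\Lambda$ be the linking matrix of this surgery, so that $\Lambda_{ii}=\tb(L_i)+1$. The Legendrian cores of the surgery tori form the \emph{dual link} $\Li^*\subset Y_\Li$, and Legendrian surgery along $\Li^*$ gives back $(S^3,\xi_{st})$. We orient $L_i^*$ so that its meridian is the framed longitude of $L_i$. Suppose that a Legendrian knot $K\subset S^3\setminus\Li$ bounds a Seifert surface $F$ in $Y_\Li$, and put $v_i=F\cdot L_i^*$. Then $K$ is homologous in the exterior of $\Li$ to the sum of the framed longitudes with multiplicities $v_i$, and the usual surgery formulas (see \cite{DK}) read
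\begin{equation}\label{e:tb}
\begin{aligned}
\tb_{S^3}(K)&=\tb_{Y_\Li}(K)+v^T\Lambda v,\\
\rot_{S^3}(K)&=\rot_{Y_\Li}(K,F)+\textstyle\sum_i v_i\rot(L_i).
\end{aligned}
\end{equation}

\subsection*{Sums along annuli}
Let $A=S^1\times[-1,1]$, with coordinates $(q,p)$. A \emph{slab} is a product of an interval with $A$, carrying the contact form $dz+p\,dq$. With its corners rounded, it is a standard neighborhood of a Legendrian knot. We call the Legendrian circles $\{z\}\times S^1\times\{0\}$ \emph{parallel copies} of this knot, and the surfaces $\{z\}\times A$ \emph{level annuli}.

Given level annuli in closed contact 3--manifolds $M$ and $M'$, remove a thin slab $[-\epsilon,\epsilon]\times A$ around each and glue the boundaries by $(z,q,p)\mapsto(-z,q,p)$. This is Avdek's Liouville connect sum, which we simply call the \emph{sum} of $M$ and $M'$. Since $A$ has one 0--handle and one 1--handle, the main theorem of \cite{Av} takes the following form.

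\begin{thm}[{\cite[Section~1.4]{Av}}]\label{t:avdek}
The sum of $M$ and $M'$ is obtained from $M\sqcup M'$ by a connected sum followed by one Legendrian surgery, both performed near the two annuli. \qed
\end{thm}

In particular, a sum of tight manifolds is tight.

Let $M_0$ be the tight $S^1\times S^2$. It is the union of two slabs glued as above; this is the open book with page $A$ and trivial monodromy. Legendrian surgery along $n\geq1$ parallel copies in one of the slabs gives the manifold $M_n$ supported by the open book with page $A$ and $n$ right--handed Dehn twists. Smoothly, $M_n$ is a circle bundle over $S^2$, the remaining parallel copies are fibers, and their contact framing is the fiber framing. Their rational Thurston--Bennequin invariants and mutual linking numbers all equal $-\frac1n$. In $M_1=(S^3,\xi_{st})$ each of them is a standard unknot.

The complement of a slab around a page of $M_0$ is again a slab. This gives the following \emph{insertion rule}. Suppose that $M'$ is obtained from $M_0$ by replacing thin slabs around some parallel copies with other contact manifolds, and that its level annulus is chosen above all of them. Then the sum of $M$ and $M'$ is obtained by inserting new parallel copies at the level annulus of $M$, and making the same replacements along them in the same order.

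\subsection*{Band sums and stabilizations}
The connected sum of two Legendrian knots is formed by removing a standard ball centered on each and gluing the boundary spheres. Its contact framing exceeds the sum of the two contact framings by one, and summing with a standard unknot does not change a Legendrian knot \cite{EH2}. We allow the two balls to lie in the same manifold, which then acquires an $S^1\times S^2$ summand.

There is also a Legendrian band sum along a Legendrian arc joining two components of a link, which does not change the ambient manifold \cite{DR}. Stabilizing the arc adds a left--handed full twist to the band. Consequently any smooth band compatible with the orientations is realized by a Legendrian arc, once we add any sufficiently large number of left--handed twists.

We shall use the stabilization theorem of Fuchs and Tabachnikov \cite{FT}, which holds in any contact 3--manifold \cite{DG2}: smoothly isotopic Legendrian knots become Legendrian isotopic after suitable stabilizations. The proof is local, and applies equally to links and to systems of arcs fixed near their ends. We need the following consequence.

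\begin{lem}\label{l:ft}
Suppose that a Legendrian link, or a system of Legendrian arcs fixed near their ends, can be moved off a closed subset of a contact 3--manifold by a smooth isotopy. After sufficiently many stabilizations of both signs on each component, it can be moved off that subset by a Legendrian isotopy. \qed
\end{lem}

\subsection*{Heegaard Floer theory}
Let $X_N(K)$ be the trace of $N$--surgery on a knot $K\subset S^3$. For $N$ large, $-X_N(K)$ minus a ball is a cobordism from $S^3_N(K)$ to $S^3$. Let
\[
\hat v_s(K)\colon\hf(S^3_N(K))\to\hf(S^3)
\]
be the map it induces in the spin$^c$ structure whose first Chern class evaluates as $2s-N$ on a capped Seifert surface. The invariant $\nu(K)$ is the least $s$ with $\hat v_s(K)\neq0$ for $N$ large, and it satisfies $\nu(K)\geq\tau(K)$ \cite{OS2,OS3}.

\begin{thm}[{Golla \cite[Theorem~1.1]{Go}}]\label{t:golla}
For a Legendrian knot $K\subset(S^3,\xi_{st})$, we have $\chat(Y_K,\xi_K)\neq0$ if and only if $\tb(K)=2\tau(K)-1$, $\rot(K)=0$ and $\nu(K)=\tau(K)$. \qed
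\end{thm}

Since $\tb+|\rot|\leq2\tau-1$ \cite{Pl}, this can be restated as
\begin{equation}\label{e:golla}
\chat(Y_K,\xi_K)=0\quad\Longleftrightarrow\quad 2\nu(K)>\tb(K)+1.
\end{equation}

\begin{defn}
Let $\Li'\subset S^3$ be a link, and let $\eta$ be an unlink in its complement whose components have linking number zero with every component of $\Li'$. Surgery along $\eta$ with coefficients $1/n_j$, $n_j>0$, gives $S^3$ again and turns $\Li'$ into a link $\Li$. We say that $\Li$ is obtained from $\Li'$ by \emph{left twisting} along $\eta$.
\end{defn}

Left twisting changes neither linking numbers nor framing coefficients. The next lemma is a standard blow--up argument.

\begin{lem}\label{l:nu}
If a knot $K$ is obtained from $K'$ by left twisting, then $\nu(K)\geq\nu(K')$.
\end{lem}

\begin{proof}
It suffices to treat a single twist, that is, the blow--down of a $(+1)$--framed unknot $\eta$. Attaching a 2--handle to $X_N(K')$ along $\eta$ gives $X_N(K)\#\CP^2$. Because the linking number is zero, the capped Seifert surfaces of $K$ and $K'$ are homologous in this manifold. By the blow--up formula \cite{OS1}, $\hat v_s(K)$ is also induced by $-X_N(K)\#\overline{\CP}{}^2$, with a spin$^c$ structure whose Chern class evaluates as $1$ on the exceptional sphere. By the composition law \cite{OS1}, applied along the rational homology sphere $S^3_N(K')$, this map factors through $\hat v_s(K')$. Thus $\hat v_s(K)\neq0$ implies $\hat v_s(K')\neq0$.
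\end{proof}

\section{Two Legendrian links}\label{s:links}

The purpose of this section is to prove the following.

\begin{prop}\label{p:links}
There are five--component Legendrian links $\Li,\Li'\subset(S^3,\xi_{st})$ with the same linking matrix $\Lambda$ such that
\begin{enumerate}
\item $\Lambda$ has a negative eigenvalue;
\item $Y_{\Li'}$ is overtwisted;
\item $Y_\Li$ is tight;
\item as a smooth link, $\Li$ is obtained from $\Li'$ by left twisting.
\end{enumerate}
\end{prop}

We begin with the graph manifold. Given a word $u$ in the letters $D,V_1,\dots,V_4$, take one parallel copy in a slab of $M_0$ for each letter, in order of increasing height. Perform Legendrian surgery along the copies labelled $D$, and let $V_i$ denote a thin slab around the copy labelled $V_i$. Call the result $M(u)$. It is the manifold $M_n$, where $n$ is the number of letters $D$ in $u$, together with some marked copies of a fixed slab $V$. Set
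\[
b_1=DV_1,\quad b_2=V_2D,\quad b_3=DV_3,\quad b_4=V_4D,\qquad w=b_1b_2b_3b_4D,
\]
and let $P$ be $M(w)=M_5$ with the interiors of $V_1,\dots,V_4$ removed.

Let $C\subset V\#V$ be the connected sum of the cores of two copies of $V$, and let $Q$ be the result of contact $\frac12$--surgery along $C$. Its boundary consists of two copies of $\del V$. Define a closed contact manifold
\[
Y=P\cup Q\cup Q
\]
by gluing one copy of $Q$ to $\del V_1\cup\del V_2$ and the other to $\del V_3\cup\del V_4$. Equivalently, form the connected sum $C_1$ of the cores of $V_1$ and $V_2$, and the connected sum $C_2$ of the cores of $V_3$ and $V_4$. Then $Y$ is given by contact $\frac12$--surgeries along $C_1,C_2\subset M_5\#2(S^1\times S^2)$.

\begin{lem}\label{l:tight}
The contact manifold $Y$ is tight.
\end{lem}

\begin{proof}
The decomposition of $Y$ is modelled on a wedge of two circles. The universal cover of this graph is the 4--valent tree. The induced cover $\widetilde Y\to Y$ has one copy of $P$ for each vertex of the tree and one copy $Q_e$ of $Q$ for each edge $e$.

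For a finite subtree $S$, take the union of the corresponding pieces, fill each remaining boundary torus with $V$, and call the result $Y_S$. An overtwisted disk in $Y$ would lift to $\widetilde Y$ and, being compact, would embed in some $Y_S$. So it suffices to show that every $Y_S$ is tight.

Choose a root of $S$. A boundary torus $\del V_i$ of a vertex piece is \emph{outgoing} unless it is glued to the edge leading towards the root. Beyond an outgoing torus lies a submanifold $R\subset Y_S$ with $\del R=\del V_i$. Either $R=V$, or $R$ consists of a piece $Q_e$ and everything beyond it. Let $\widehat R$ be the closed manifold obtained from $M(b_i)$ by replacing $V_i$ with $R$. We claim that $\widehat R$ is tight, and argue by induction on the number of edges in $R$.

If $R=V$, then $\widehat R=(S^3,\xi_{st})$. Otherwise, let $\del V_j$ be the torus along which $Q_e$ meets the vertex piece at the far end of $e$. Let $R_k$, $k\neq j$, lie beyond the other three tori of that piece. Consider
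\[
E=\bigl(M(b_i)\setminus V_i\bigr)\cup Q_e\cup\bigl(M(b_jD)\setminus V_j\bigr).
\]
This is contact $\frac12$--surgery along the connected sum of a standard unknot in $M(b_i)=S^3$ and a parallel copy in $M(b_jD)=M_2$. The unknot summand has no effect, and the $\frac12$--surgery cancels the two Legendrian surgeries defining $M_2$. Hence $E\cong M_0$ is tight.

The word $w$ is obtained from $b_jD$ by inserting the three words $b_k$, $k\neq j$. The level annuli at the places of insertion are disjoint from $V_j$, so they survive in $E$. By the insertion rule, $\widehat R$ is the sum of $E$ with the three manifolds $\widehat R_k$ along these annuli. The $\widehat R_k$ are tight by induction, so $\widehat R$ is tight by Theorems~\ref{t:wand} and~\ref{t:avdek}. This proves the claim.

Finally, $w$ is obtained from the word $D$ by inserting $b_1,\dots,b_4$. Thus $Y_S$ is the sum of $M(D)=S^3$ with the four manifolds $\widehat R$ belonging to the root, and it is tight.
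\end{proof}

\begin{rem}
Each copy of $Q$ uses three Legendrian surgeries in this argument, one at its near end and two at its far end. A direct argument of this kind for $Y$ would therefore need six. In the cover five suffice, because each vertex of a rooted tree is the far end of at most one edge. This saving produces the negative eigenvalue below.
\end{rem}

\begin{proof}[Proof of Proposition~\ref{p:links}]
The letters $V_1,V_2$ are adjacent in $w$, and so are $V_3,V_4$. Let $U_1\supset V_1\cup V_2$ and $U_2\supset V_3\cup V_4$ be disjoint slabs in $M(w)$ which miss the surgeries.

Let $H$ be the result of contact $\frac15$--surgery along the trefoil $J$; it is a tight rational homology sphere. Sum $H$ and $M(w)$ along a level annulus near $J$ and a level annulus above the last letter of $w$. By the insertion rule, the result is given by five $(+1)$--surgeries and five $(-1)$--surgeries along parallel copies of $J$, so it is $(S^3,\xi_{st})$. This sphere contains $U_1$ and $U_2$. By Theorem~\ref{t:avdek} there is a Legendrian knot
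\[
L_0\subset S^3\setminus(U_1\cup U_2)\qquad\text{with}\qquad Y_{L_0}=H\#M(w),
\]
where $U_1$ and $U_2$ occupy their original positions in the second summand.

\smallskip
\emph{The link $\Li'$.} Let $C_i'\subset U_i$ be the Legendrian $(2,1)$--cable whose front, in the $(q,z)$--annulus, is obtained from the cores of $V_{2i-1}$ and $V_{2i}$ by inserting one crossing. Relative to the product structure of $U_i$, its contact framing is $1$ and its cabling framing is $2$. Let $\Li'$ consist of $L_0$, the knots $C_1',C_2'$, and one Legendrian push--off of each $C_i'$. Then $Y_{\Li'}=H\#Y'$, where $Y'$ is given by contact $\frac12$--surgeries along $C_1',C_2'\subset M_5$.

In $M_5$ the knot $C_i'$ has rational Thurston--Bennequin invariant $1-\frac45=\frac15$, and the linking number of $C_1'$ and $C_2'$ is $-\frac45$. The rational linking matrix of the four $(+1)$--surgeries is therefore
\[
\Lambda_0=\frac15\begin{pmatrix}6&1&-4&-4\\1&6&-4&-4\\-4&-4&6&1\\-4&-4&1&6\end{pmatrix},
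\]
and $(1,1,1,1)$ is an eigenvector with eigenvalue $-\frac15$. Since $\Lambda_0$ is the Schur complement in $\Lambda$ of the diagonal entry of $L_0$, statement (1) follows.

The slope $\frac32$ of the surgery on $C_i'$ has distance one from the cabling slope $2$, so the surgery turns $U_i$ into a solid torus. The complement of $U_1\cup U_2$ in the circle bundle $M_5$ is a thickened torus. Hence $Y'$ has Heegaard genus at most one. If it were tight, it would be Stein fillable \cite{El,Gi,Ho}. Undoing the four $(+1)$--surgeries gives a Stein cobordism from $Y'$ to $M_5$ with rational intersection form $-\Lambda_0$. We would thus get a Stein filling of $M_5$ with $b_2^+>0$. This is impossible, because $M_5$ is supported by a planar open book and so all its fillings have $b_2^+=0$ \cite{Et2}. This proves (2).

\smallskip
\emph{The link $\Li$.} Inside $U_1,U_2\subset S^3$, form the connected sums of cores which define $C_1$ and $C_2$. This turns $S^3$ into the tight $N=\#2(S^1\times S^2)$. Let $\Li_N\subset N$ consist of $L_0$, the knots $C_1,C_2$, and one Legendrian push--off of each $C_i$. Contact $(+1)$--surgery along $\Li_N$ gives $H\#Y$, which is tight by Lemma~\ref{l:tight}.

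Smoothly, $C_i'$ is a band sum of the cores of $V_{2i-1}$ and $V_{2i}$ along a half--twisted band. Let $\eta_i$ be a small unknot encircling this band. Then 0--surgery along $\eta_1\cup\eta_2$ turns $(S^3,\Li')$ into $(N,\Li_N)$. This identification respects the contact framings, because for both $C_i$ and $C_i'$ the contact framing exceeds the sum of the framings of the two cores by one.

Let $\gamma_i\subset N\setminus\Li_N$ be a meridian of $\eta_i$. Make it Legendrian, and stabilize it until Legendrian surgery along it has smooth coefficient $-n_i<0$ in this diagram. By a slam--dunk, the surgeries along $\eta_i$ and $\gamma_i$ together amount to $1/n_i$--surgery along $\eta_i$. Legendrian surgery along $\gamma_1\cup\gamma_2$ therefore turns $N$ into a tight 3--sphere, which is standard by \cite{El}.

Let $\Li$ be the image of $\Li_N$ in this sphere. As a framed link it is obtained from $\Li'$ by left twisting along $\eta_1\cup\eta_2$. This proves (4) and the equality of the linking matrices. Finally, $Y_\Li$ is obtained from $H\#Y$ by Legendrian surgery along $\gamma_1\cup\gamma_2$, so (3) follows from Theorem~\ref{t:wand}.
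\end{proof}

\begin{cor}\label{c:links}
For every even integer $d$ there are Legendrian links $\Li,\Li'$ with the same linking matrix $\Lambda$, satisfying {\rm(2)--(4)} of Proposition~\ref{p:links}, and an integer vector $v$ with
\[
v^T\Lambda v=d,\qquad \sum_i v_i\rot(L_i)=0,
\]
where the $L_i$ are the components of $\Li$.
\end{cor}

\begin{proof}
Replace each link of Proposition~\ref{p:links} by the split union of two copies of itself. The linking form is now negative definite on a rational plane. This plane contains a nonzero integer vector $v$ with $\sum v_i\rot(L_i)=0$. After multiplying $v$ by a large even number, $v^T\Lambda v$ is even and at most $d$. Adding a split copy of $J$ to both links, with coefficient $1$ in $v$, raises $v^T\Lambda v$ by $2$ and leaves $\sum v_i\rot(L_i)$ unchanged. We repeat this until $d$ is reached. Split unions give connected sums, so (2)--(4) persist.
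\end{proof}

\section{Proofs}\label{s:proofs}

We pass from links to knots by sliding $K_0$ over the link. It is convenient to describe the slides in terms of the dual link.

Let $\Li\subset(S^3,\xi_{st})$ be any Legendrian link. Place $K_0$ in a Darboux ball $B\subset Y_\Li\setminus\Li^*$. Let $N_0\subset B$ be a standard neighborhood of $K_0$ whose convex boundary is ruled by meridians. Surgeries along $K_0$ will take place in the interior of $N_0$. Choose distinct ruling curves $m_1,\dots,m_\ell$ and an orientation of each; call $m_j$ \emph{positive} or \emph{negative} according to its linking number with $K_0$. Join the $m_j$ to components of $\Li^*$ by disjoint Legendrian arcs $\alpha_j$ outside $N_0$, one for each $m_j$, so that the associated bands respect the orientations. Let $\Li^\sharp\subset Y_\Li\setminus K_0$ be the resulting band sum. Let $a_i^+$ and $a_i^-$ be the numbers of positive and negative meridians joined to $L_i^*$, and put $v_i=a_i^+-a_i^-$.

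The $m_j$ are standard unknots, and they bound disjoint disks in $N_0$ whose interiors miss $\Li^*$ and the arcs. Hence $\Li^\sharp$ is Legendrian isotopic to $\Li^*$ in $Y_\Li$, by an isotopy which crosses $K_0$. Legendrian surgery along $\Li^\sharp$ thus gives $(S^3,\xi_{st})$. Let $K$ be the image of $K_0$ in this sphere. We call $K$ a \emph{slide of $K_0$ over $\Li$}. Its smooth type depends only on the smooth data, including the framings of the bands. A Seifert surface for $K_0$ in $B$ has intersection number $v_i$ with the $i$--th component of $\Li^\sharp$, so \eqref{e:tb} gives
\begin{equation}\label{e:slide}
\tb(K)=\tb(K_0)+v^T\Lambda v,\qquad \rot(K)=\rot(K_0)+\sum_i v_i\rot(L_i).
\end{equation}

\begin{lem}\label{l:slidetight}
Suppose that $Y_\Li$ is tight. If a contact surgery along $K_0\subset(S^3,\xi_{st})$ is tight, then so is the corresponding surgery along $K$.
\end{lem}

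\begin{proof}
Let $Z$ be the result of the surgery along $K_0\subset S^3$. The same surgery along $K_0\subset B\subset Y_\Li$ gives $Y_\Li\#Z$. The surgery along $K$ is obtained from this manifold by Legendrian surgery along $\Li^\sharp$, so Theorem~\ref{t:wand} applies.
\end{proof}

\begin{lem}\label{l:slideot}
Suppose that $Y_\Li$ is overtwisted. There is an integer $a$, depending only on $\Li$, with the following property. If $a_i^\pm\geq a$ for all $i$, then $(Y_K,\xi_K)$ is overtwisted once the arcs $\alpha_j$ have been stabilized sufficiently many times with both signs.
\end{lem}

\begin{proof}
The link $\Li^*$ can be moved off an overtwisted disk by a smooth isotopy. By Lemma~\ref{l:ft} there is an $a$ such that $\Li^*$ has overtwisted complement once each component has been stabilized at least $a$ times with each sign.

Let $Z$ be the result of contact $(+1)$--surgery along $K_0\subset Y_\Li$. Since $(Y_K,\xi_K)$ is Legendrian surgery along $\Li^\sharp\subset Z$, it suffices to show that $Z\setminus\Li^\sharp$ is overtwisted.

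We first show that the meridians $m_j$ destabilize in $Z$. The surgery turns $N_0$ into a standard neighborhood $N_1$ of the dual knot. On $\del N_1$ the $m_j$ have slope $-1$ relative to the contact framing of that knot. So $N_1$ contains a boundary--parallel pre--Lagrangian torus whose leaves are parallel to the $m_j$. Join the $m_j$ to distinct leaves by disjoint parallel annuli $A_j$. The contact planes twist $-1$ times along $m_j$ and $0$ times along the leaf, relative to $A_j$. We can therefore make $A_j$ convex, and its dividing set consists of one boundary--parallel arc with ends on $m_j$, possibly together with core circles. The resulting bypass shows that $m_j$ is isotopic, within a neighborhood of $A_j$, to a stabilization of a Legendrian knot $m_j'$ \cite{Ho,EH1}.

The sign of this stabilization is determined by the Euler number of the contact structure on $A_j$ relative to the tangent field of $\del A_j$. The $A_j$ are isotopic through annuli with Legendrian boundary, so coherently oriented meridians have the same sign. Reversing the orientation of a knot reverses the sign of a stabilization. Thus the positive meridians destabilize with one sign, and the negative meridians with the other.

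Apply an ambient contact isotopy, supported near the annuli, after which each $m_j$ is $m_j'$ with a zigzag in a small ball away from the foot of $\alpha_j$. The arcs can be pushed smoothly out of these balls in the complement of $\Li^*\cup\bigcup m_j$. By Lemma~\ref{l:ft} this can be done by a Legendrian isotopy if the arcs are sufficiently stabilized. The zigzags are then zigzags of the band sum, and we slide them along it onto $\Li^*$. So $\Li^\sharp$ is Legendrian isotopic in $Z$ to a band sum of
\[
\Li^s\cup m_1'\cup\dots\cup m_\ell',
\]
where $\Li^s$ is $\Li^*$ with at least $a$ stabilizations of each sign on each component.

The complement of $\Li^s$ in $Y_\Li$ is overtwisted, and it remains so after removal of the Darboux ball $B$. The $m_j'$ lie in the surgered ball, so $Z$ contains an overtwisted disk $\Delta$ disjoint from $\Li^s\cup\bigcup m_j'$. The arcs can be pushed smoothly off $\Delta$ in the complement of this link. By Lemma~\ref{l:ft} they can be pushed off by a Legendrian isotopy after further stabilizations. These stabilizations commute with the earlier steps, so they may be made at the outset. The band sum then misses $\Delta$, as required.
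\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:shift}]
Take $\Li$, $\Li'$ and $v$ from Corollary~\ref{c:links}, and let $\eta$ be the unlink along which $\Li'$ is twisted to give $\Li$. Let $a$ be the integer given by Lemma~\ref{l:slideot} for $\Li'$, and choose $a_i^\pm\geq a$ with $a_i^+-a_i^-=v_i$.

Smoothly, $Y_\Li$ is obtained from $Y_{\Li'}$ by surgery along $\eta$, and this identifies the two framed dual links. Choose a ball, meridians and bands in $Y_{\Li'}\setminus\eta$ with the multiplicities $a_i^\pm$. They determine smooth data of the same kind in $Y_\Li$. After adding sufficiently many left--handed twists to the bands, we can realize the same smooth data by Legendrian arcs in both contact manifolds, with the arcs in $Y_{\Li'}$ stabilized as Lemma~\ref{l:slideot} requires. Let $K$ and $K'$ be the resulting slides of $K_0$ over $\Li$ and $\Li'$.

By \eqref{e:slide},
\[
\tb(K)=\tb(K')=\tb(K_0)+d,\qquad \rot(K)=\rot(K_0).
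\]
The assertion about tight surgeries along $K$ is Lemma~\ref{l:slidetight}.

It remains to compute the contact invariant. Retracting the bands and the meridian disks, which miss $\eta$, exhibits $K'$ as a smooth band sum of $K_0$ with framed longitudes of $\Li'$. Hence $K'$ has linking number zero with each component of $\eta$, and $K$ is obtained from $K'$ by left twisting along $\eta$. By Lemma~\ref{l:slideot} the manifold $(Y_{K'},\xi_{K'})$ is overtwisted, so its contact invariant vanishes \cite{OS0}. Lemma~\ref{l:nu} and \eqref{e:golla} give
\[
2\nu(K)\geq2\nu(K')>\tb(K')+1=\tb(K)+1.
\]
A second application of \eqref{e:golla} shows that $\chat(Y_K,\xi_K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Theorem~\ref{t:shift} with $K_0=J$ and $d=t-1$. All contact surgeries along $J$ are tight, so the same holds for $K$. The class $c^+$ is the image of $\chat$ in $HF^+$, so it vanishes as well.
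\end{proof}

\section{Examples with nonzero rotation number}\label{s:examples}

The knots $K_0$ needed for Theorem~\ref{t:rot} are cables of the trefoil. We study them by transverse surgery, in the spirit of Baldwin and Etnyre \cite{BE}, using the following gluing theorem.

\begin{thm}[Colin \cite{Co2}]\label{t:colin}
Let $\Sigma$ be an incompressible pre--Lagrangian torus in a contact 3--manifold $M$. If every component of $M\setminus\Sigma$ is universally tight, then so is $M$. \qed
\end{thm}

We also recall a well--known fact.

\begin{lem}\label{l:circle}
Suppose that a circle acts on a connected, open contact 3--manifold without fixed points, preserving the contact structure and with orbits transverse to it. Then the contact structure is universally tight.
\end{lem}

\begin{proof}
Normalize the contact form to take the value $1$ on the generator of the action. The quotient is an open 2--orbifold, so the universal cover of the manifold is $\R^2\times\R$. The form lifts to $dt+\beta$, where $d\beta$ is an area form on $\R^2$. Every compact disk in $(\R^2,d\beta)$ embeds symplectically in the standard plane, and this embedding lifts to a contact embedding of its preimage in the standard $\R^3$.
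\end{proof}

\begin{prop}\label{p:cable}
For every $k\geq2$ there is a Legendrian knot $K_k\subset(S^3,\xi_{st})$ with $\tb(K_k)=k$ and $\rot(K_k)=1-k$ which has a universally tight contact $r$--surgery for every rational $r>0$ with $1/r\notin\Z$.
\end{prop}

\begin{proof}
Let $T$ be the positive transverse push--off of $J$. It has self--linking number $1$, so by \cite{Et1} it is transversely isotopic to a regular orbit of the circle action on $S^3$ with weights $(2,3)$. By Lemma~\ref{l:circle}, $S^3\setminus T$ is universally tight.

Since $\tb(J)=1$, the knot $T$ has standard neighborhoods of every slope less than $1$ (see \cite{BE}). Choose one of slope greater than $\frac1k$. On it the contact structure is the kernel of
\[
\alpha=\cos\phi\,dz+\sin\phi\,d\theta,
\]
where $T=\{\phi=0\}$, the $\theta$--circles are meridians and the $z$--circles are Seifert longitudes. The characteristic foliation of a torus $\{\phi=\text{const}\}$ has slope $d\theta/dz=-\cot\phi$. Let $\Sigma=\{\phi=\phi_0\}$ be the torus of slope $\frac1k$. The field $X=k\del_z+\del_\theta$ generates a circle action preserving $\alpha$, and $\alpha(X)>0$ for $\phi<\phi_0$.

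Let $K_k$ be an orbit of $X$ on $\Sigma$. It is a Legendrian $(k,1)$--cable of the trefoil whose contact framing is the cabling framing, so $\tb(K_k)=k$. Its positive transverse push--off $T_k$ is a nearby orbit inside $\Sigma$. This is a $k$--braid around $T$ with $k-1$ positive crossings, so its self--linking number is $k+(k-1)$. Hence $\rot(K_k)=k-(2k-1)=1-k$.

Near $T_k$ there are coordinates in which
\[
X=\del_t,\qquad \alpha/\alpha(X)=dt+h\,d\psi,
\]
where $(\sqrt h,\psi)$ are polar coordinates on a normal disk. The $t$--circles give the cabling framing. Replace $T_k$ by the torus $\{h=0\}$ and extend the form to $-1/r\leq h\leq0$. Then collapse the characteristic leaves of $\{h=-1/r\}$, which have slope $r$. This is inadmissible transverse surgery along $T_k$, and it agrees with one of the contact $r$--surgeries along $K_k$ \cite[Theorem~1.2]{Con1}.

The circle action extends over the new solid torus, preserving the contact structure and remaining transverse to it. Write $r=a/b$ in lowest terms; by hypothesis $a\geq2$. The region inside $\Sigma$ is now Seifert fibered over a disk with two exceptional fibers, of orders $k$ and $a$. Its boundary is therefore incompressible, and its interior is universally tight by Lemma~\ref{l:circle}. The region outside $\Sigma$ is a trefoil complement whose inclusion in $S^3\setminus T$ is a homotopy equivalence. So it too has incompressible boundary and is universally tight. Theorem~\ref{t:colin} completes the proof.
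\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rot}]
The case $\rho=0$ is contained in Theorem~\ref{t:main}. Otherwise, after reversing orientation we may assume that $\rho=1-k$ with $k\geq2$. Then $t-k$ is even, and we apply Theorem~\ref{t:shift} with $d=t-k$ to the knot $K_k$ of Proposition~\ref{p:cable}.
\end{proof}

\end{document}
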